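\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\supp}{\operatorname{supp}}

\title[Uniqueness for eigenfunction series on surfaces]{A note on Cantor's uniqueness theorem for eigenfunction series of polynomial growth on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a distribution on a closed Riemannian surface vanishes if its eigenfunction expansion converges to zero at every point. On the two-sphere this solves the uniqueness problem for Laplace series in the class of all series of polynomial growth, without Rudin's assumption that the Riemann function is continuous. The sum may be any function in $L^{p}$ with $p>1$, and convergence may fail on a countable union of closed sets of dimension less than one. The proof shows that a counterexample would look like a multiple layer on a line, first along a sequence of shrinking balls and then at a single point, where this is forbidden by propagation of singularities.
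\end{abstract}
\maketitle

Let $(M,g)$ be a smooth closed connected surface, $\Delta\leq0$ its Laplace--Beltrami operator, and $0=\lambda_{0}<\lambda_{1}<\cdots$ the distinct eigenvalues of $P=\sqrt{-\Delta}$. We consider formal series and their partial sums
\begin{equation}\label{series}
\sum_{\ell\geq0}Y_{\ell},\qquad PY_{\ell}=\lambda_{\ell}Y_{\ell},\qquad S_{\lambda}(x)=\sum_{\lambda_{\ell}\leq\lambda}Y_{\ell}(x).
\end{equation}
The uniqueness problem asks whether all the $Y_{\ell}$ must vanish if $S_{\lambda}(x)\to0$ for every $x$. For the circle this is Cantor's theorem of 1870. For the round sphere $S^{2}$, where $Y_{\ell}$ is a spherical harmonic of degree $\ell$ and \eqref{series} is called a Laplace series, it is a long-standing question; see \cite{Rudin50} and \cite{ShapiroBook}. We say that the series has \emph{polynomial growth} if
\begin{equation}\label{poly}
\norm{Y_{\ell}}_{L^{2}(M)}\leq C(1+\lambda_{\ell})^{B}
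\end{equation}
for some $B$ and $C$, however large. These are exactly the expansions of distributions.

We have two aims.
\begin{enumerate}
\item To prove uniqueness for all series of polynomial growth, on every closed surface.
\item To do so while allowing non-zero sums, exceptional sets, and summability in place of convergence.
\end{enumerate}
The results are Theorems \ref{thm:conv} and \ref{thm:heat}. They do not cover series that violate \eqref{poly}, or sums that are merely integrable.

Earlier work proceeds through the Riemann function $-\sum_{\ell\geq1}\lambda_{\ell}^{-2}Y_{\ell}$.
\begin{itemize}
\item Rudin \cite{Rudin50} proved uniqueness on $S^{2}$ under the assumption that the Riemann function is continuous. He allows Abel summation and integrable sums. This is the closest result that we know. See also \cite{Rudin55} and \cite{Meaney}.
\item Shapiro \cite{Shapiro57} and Cooke \cite{Cooke} together settled the flat torus $\mathbb{T}^{2}$.
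\item Bourgain \cite{Bourgain} settled $\mathbb{T}^{d}$ for all $d$, and Ash and Wang \cite{AshWang} extended his theorem to integrable sums.
\end{itemize}
On tori the first step is a Cantor--Lebesgue theorem \cite{Cooke,Connes}: convergence forces $\norm{Y_{\ell}}_{L^{2}}\to0$, so the Riemann function has some regularity to begin with. This step fails on the sphere. There an everywhere convergent series can grow like any prescribed power (Example \ref{ex:beams}), and its Riemann function need not be a function at all.

The example to keep in mind is the double layer on the equator of $S^{2}$, that is, the normal derivative of arc length measure. By symmetry its heat evolution vanishes on the equator. Its expansion is therefore summable to zero everywhere, although it does not converge. Suppose now that $u\neq0$ is a distribution whose expansion does converge to zero everywhere, and let $Z$ be its support. The proof is organised around four observations.

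\begin{description}
\item[Observation 1] By Baire's theorem the partial sums are locally bounded on a dense open set $U$. The wave group then gives $u$ a definite amount of regularity in the direction of each geodesic that meets $U$.
\item[Observation 2] If $z$ is a point of $Z$ nearest to some point of $U$, one such direction is an exterior normal to $Z$ at $z$. These points are dense in $Z$.
\item[Observation 3] By Baire's theorem on $Z$, the heat evolution of $u$ is bounded on a relatively open part of $Z$. Wherever that evolution is very large nearby, $Z$ must stay very close to its nodal set. After magnification $u$ then looks like a multiple layer on a line.
\item[Observation 4] A layer of the highest order that occurs persists under all further magnification. It can therefore be followed down to one of the points in Observation 2. But a layer is singular precisely in its normal direction.
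\end{description}

Several ingredients are borrowed. The use of Baire's theorem and the final maximum principle are classical in uniqueness theory \cite{Rudin50,Shapiro57,Bourgain,AshWang}. The wave equation approach to pointwise convergence is developed in \cite{PinskyTaylor}. Sets on which a heat evolution vanishes for all time, and their study by microlocal arguments at nearest points, appear in the work of Agranovsky and Quinto \cite{AQ}. We measure size with Peetre's maximal function \cite{Peetre}. Our compactness arguments follow the pattern of Simon's scaling method \cite{Simon} and of improvement of flatness in regularity theory.

In Section \ref{sec:unique} we state the theorems and reduce them to a proposition about distributions in the plane. In Section \ref{sec:flat} we analyse the limits of such distributions under magnification. In Section \ref{sec:point} we prove Observation 4, which completes the argument. In Section \ref{sec:ex} we test the hypotheses against examples on the sphere.

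\section{Uniqueness theorems on $M$}\label{sec:unique}

\begin{thm}\label{thm:conv}
Suppose that the series \eqref{series} has polynomial growth. Let $E\subset M$ be a countable union of closed sets, each of Hausdorff dimension less than $1$, and let $f\in L^{p}(M)$ with $p>1$. If $\sup_{\lambda}|S_{\lambda}(x)|<\infty$ for every $x\notin E$ and $S_{\lambda}\to f$ almost everywhere, then \eqref{series} is the eigenfunction expansion of $f$.

In particular, if $S_{\lambda}(x)\to0$ for every $x\in M$, then $Y_{\ell}=0$ for all $\ell$.
\end{thm}

This follows from a statement about summability. For integers $j\geq0$ define the continuous functions
$$B_{j}(x)=\max_{j\leq\lambda\leq j+1}|S_{\lambda}(x)-S_{j}(x)|.$$

\begin{thm}\label{thm:heat}
Let $u\in\mathcal{D}'(M)$ have the expansion \eqref{series}, let $f\in L^{p}(M)$ with $p>1$, and let $0\leq\alpha<1/2$. Let $E$ be a countable union of closed sets, each of Hausdorff dimension less than $1-2\alpha$. Suppose that
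\begin{equation}\label{hyp}
\sup_{0<t\leq1}|e^{t\Delta}u(x)|<\infty\quad\text{and}\quad\sup_{j}\,(1+j)^{-\alpha}B_{j}(x)<\infty
\end{equation}
for every $x\notin E$, and that $e^{t\Delta}u\to f$ almost everywhere as $t\to0$. Then $u=f$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
The series converges in $\mathcal{D}'(M)$ to some $u$, and
$$e^{t\Delta}u(x)=\int_{0}^{\infty}2t\lambda e^{-t\lambda^{2}}S_{\lambda}(x)\,d\lambda.$$
So boundedness and convergence of $S_{\lambda}(x)$ pass to $e^{t\Delta}u(x)$. Apply Theorem \ref{thm:heat} with $\alpha=0$.
\end{proof}

The core of Theorem \ref{thm:heat} is Euclidean. For $W\in\Sch'(\R^{2})$ write
$$W_{z,r}(y)=W(z+ry),\qquad h(y)=(4\pi)^{-1}e^{-|y|^{2}/4},\qquad h_{\rho}(y)=\rho^{-2}h(y/\rho).$$
Fix $1<\beta<\gamma<2$ and a real compactly supported distribution $T$ on $\R^{2}$. An open cone $\Gamma\subset\R^{2}\setminus\{0\}$ is \emph{tame} on an open set $O$ if, whenever $\hat{\Phi}\in C_{c}^{\infty}(\Gamma)$,
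$$|\langle T_{x,r},\Phi\rangle|\leq C_{\Phi}r^{-\beta}\qquad(x\in O,\ 0<r\leq1).$$
A point $z\in\supp T$ is \emph{exposed} if there is a unit vector $\nu$ with the following two properties.
\begin{itemize}
\item $\nu\cdot(x-z)\leq o(|x-z|)$ as $x\to z$ in $\supp T$.
\item $\nu$ lies in a cone that is tame on a neighbourhood of $z$.
\end{itemize}

\begin{prop}\label{prop:main}
Let $Z=\supp T$ and let $V$ be an open set meeting $Z$. Suppose that the exposed points are dense in $Z\cap V$, and that
\begin{equation}\label{onZ}
|\langle T_{z,r},h+r\Psi_{z,r}\rangle|\leq Cr^{-\beta}\qquad(z\in Z\cap V,\ 0<r\leq1)
\end{equation}
for some family $\Psi_{z,r}$ that is bounded in $\Sch$. Then there is an open set $V'\subset V$ meeting $Z$ such that $\{r^{\gamma}T_{x,r}:x\in V',\ 0<r\leq1\}$ is bounded in $\Sch'$.
\end{prop}

We prove this in Sections \ref{sec:flat} and \ref{sec:point}. To apply it we need two standard facts.

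First, $e^{itP}$ is unitary on $L^{2}$ and moves wave front sets by the geodesic flow \cite[Chapter 4]{Sogge}.

Second, the heat kernel is positive, and away from the diagonal it is $O(t^{\infty})$ with all its derivatives. Near the diagonal it equals
\begin{equation}\label{parametrix}
(4\pi t)^{-1}e^{-d(x,x')^{2}/4t}\sum_{j\leq j_{0}}t^{j}b_{j}(x,x'),\qquad b_{j}\in C^{\infty},\quad b_{0}(x,x)=1,
\end{equation}
up to an error that is $O(t^{l})$ in $C^{l}$, for any given $l$, when $j_{0}$ is large \cite[Theorem 2.30]{BGV}. In particular $|e^{t\Delta}f|\leq Ct^{-1/p}\norm{f}_{L^{p}}$ for $t\leq1$.

\begin{proof}[Proof of Theorem \ref{thm:heat}]
We may assume that $u$ and $f$ are real. For $J\in\mathbb{N}$ let $X_{J}$ be the closed set on which both suprema in \eqref{hyp} are at most $J$. By Baire's theorem the union $U$ of the interiors of the $X_{J}$ is dense. By dominated convergence $u=f$ on $U$. Thus $Z=\supp(u-f)$ is disjoint from $U$. We assume that $Z\neq\emptyset$ and derive a contradiction.

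\smallskip
\emph{Step 1. Let $s>\frac{1}{2}+\alpha$. If the geodesic determined by a covector $(z,\xi)$ meets $U$, then $u=u_{1}+u_{2}$ with $u_{1}\in H^{-s}(M)$ and $(z,\xi)\notin WF(u_{2})$.}

Put $v=(1+P^{2})^{-s/2}u$. For $\psi\in C_{c}^{\infty}(\R)$, the Fourier transform in $t$ of $\psi(t)e^{itP}v$ is
$$\sum_{\ell}b_{\tau}(\lambda_{\ell})Y_{\ell}(x),\qquad b_{\tau}(\lambda)=\hat{\psi}(\tau-\lambda)(1+\lambda^{2})^{-s/2}.$$
By partial summation, the terms with $j<\lambda_{\ell}\leq j+1$ contribute at most
$$B_{j}(x)\Big(|b_{\tau}(j+1)|+\int_{j}^{j+1}|b_{\tau}'|\Big).$$
On $X_{J}$ the whole sum is therefore $O((1+|\tau|)^{\alpha-s})$, which is square integrable in $\tau$. By Plancherel's theorem $e^{itP}v\in L^{2}_{loc}(\R\times U)$. Hence $e^{itP}v\in L^{2}_{loc}(U)$ for almost every $t$.

The times at which $e^{itP}$ carries $(z,\xi)$ to a covector over $U$ form a non-empty open set, so we may choose such a time $t$ in it. Let $\zeta\in C_{c}^{\infty}(U)$ equal $1$ near the base point of that covector. In
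$$v=e^{-itP}\zeta e^{itP}v+e^{-itP}(1-\zeta)e^{itP}v$$
the first term is in $L^{2}$, and $(z,\xi)$ is not in the wave front set of the second. Now apply $(1+P^{2})^{s/2}$.

\smallskip
\emph{Step 2. A closed set $E'$ of dimension less than $1-2\alpha$ contains no non-empty relatively open part of $Z$.}

Suppose that $E'$ contains all points of $Z$ near some $z\in Z$. Choose $\alpha<\epsilon<\frac12$ with $\dim E'<1-2\epsilon$, and put $s=\frac{1}{2}+\epsilon$. Some geodesic from $z$ meets $U$. So in local coordinates there are a real cutoff $\chi$, equal to $1$ near $z$, and an open cone $\Gamma$ such that $\supp\chi(u-f)\subset E'$ and
$$\int_{\Gamma}|\widehat{\chi u}(\xi)|^{2}(1+|\xi|)^{-2s}\,d\xi<\infty.$$
In polar coordinates this shows that, for almost every unit vector $\omega\in\Gamma$, the push-forward of $\chi u$ under $x\mapsto\omega\cdot x$ is in $H^{-\epsilon}(\R)$. The push-forward $w$ of $\chi(u-f)$ then lies in $H^{-\epsilon}+L^{1}$, and its support is compact and has dimension less than $1-2\epsilon$.

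Cover that support by finitely many open intervals $I$ with $\sum|I|^{1-2\epsilon}$ as small as we please. Let $\varphi_{I}$ be rescaled bumps with values in $[0,1]$, equal to $1$ on $I$ and supported in $2I$. The function $\varphi=\max_{I}\varphi_{I}$ satisfies
$$|\varphi(x)-\varphi(x')|^{2}\leq\sum_{I}|\varphi_{I}(x)-\varphi_{I}(x')|^{2},$$
so $\norm{\varphi}_{H^{\epsilon}}^{2}\leq C\sum|I|^{1-2\epsilon}$. After a slight mollification we obtain smooth functions with values in $[0,1]$ that equal $1$ near $\supp w$, and whose $H^{\epsilon}$ norms and measures of support tend to zero. Multiplying any test function by these shows that $w=0$. So the Fourier transform of $\chi(u-f)$ vanishes on $\Gamma$. It is entire, hence zero, contradicting $z\in Z$.

\smallskip
\emph{Step 3. There are $J$, $\gamma<2$ and an open set $V'$ with $\emptyset\neq Z\cap V'\subset X_{J}$ and}
\begin{equation}\label{subcrit}
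|e^{t\Delta}u|+e^{t\Delta}|f|\leq Ct^{-\gamma/2}\quad\text{on }V',\qquad0<t\leq1.
\end{equation}

By Step 2 and Baire's theorem on $Z$, there are $J$ and an open set $V$ with $\emptyset\neq Z\cap V\subset X_{J}$. We may take $V$ relatively compact in a small isothermal chart, in which $g=c(x)^{2}|dx|^{2}$. Let $T=\chi(u-f)$, where $\chi$ is a real cutoff supported in the chart and equal to $1$ near $\overline{V}$. Choose $\frac{1}{2}+\alpha<s<1$, put $\beta=\max(1+s,2/p)$, and fix $\gamma\in(\beta,2)$.

In \eqref{parametrix} put $t=c(x)^{2}r^{2}$ and $x'=x+ry$. Then $d(x,x')^{2}/t$ is smooth in $(r,y)$, is comparable with $|y|^{2}$, and equals $|y|^{2}$ at $r=0$. Taking account of the volume element $c(x')^{2}dx'$, we obtain
\begin{equation}\label{kernel}
e^{c(x)^{2}r^{2}\Delta}(u-f)(x)=\langle T_{x,r},h+r\Psi_{x,r}\rangle+O(1)\qquad(x\in V,\ 0<r\leq1)
\end{equation}
with $\Psi_{x,r}$ bounded in $\Sch$. For $x\in Z\cap V$ the left side is $O(r^{-2/p})$, so \eqref{onZ} holds.

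Next we find exposed points. Given $z_{0}\in Z\cap V$, take $x_{0}\in U$ very close to $z_{0}$, and let $z$ be a point of $Z$ nearest to $x_{0}$. Then $d(z,z_{0})\leq2d(x_{0},z_{0})$. The function $d(x_{0},\cdot)$ is smooth near $z$. Let $\nu$ be the unit vector opposite to its gradient at $z$. Then
$$\nu\cdot(x-z)\leq C|x-z|^{2}\qquad\text{for }x\in Z\text{ near }z.$$
The geodesic determined by $(z,-\nu)$ passes through $x_{0}$, so Step 1 splits $u$ as $u_{1}+u_{2}$ at this covector. Let $\Gamma$ be a narrow cone about $\nu$, let $\hat{\Phi}\in C_{c}^{\infty}(\Gamma)$, and let $x$ be near $z$. The contributions of $u_{1}$, $u_{2}$ and $f$ to $\langle T_{x,r},\Phi\rangle$ are $O(r^{-1-s})$, $O(1)$ and $O(r^{-2/p})$ respectively. Thus $z$ is exposed.

Proposition \ref{prop:main} now applies, and together with \eqref{kernel} it gives \eqref{subcrit}.

\smallskip
\emph{Step 4. We have $u=f$ on $V'$.}

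For either sign let $w=\pm u+|f|+J+1$. Then
\begin{equation}\label{liminf}
\liminf_{t\to0}e^{t\Delta}w(x)\geq1\qquad(x\in V').
\end{equation}
For $x\in Z$ this holds because $x\in X_{J}$. For $x\notin Z$ it holds because $e^{t\Delta}(u-f)(x)\to0$. By \eqref{subcrit} the distribution
$$F=-\int_{0}^{1}e^{t\Delta}w\,dt$$
is a continuous function on $V'$. It satisfies $\Delta F=w-e^{\Delta}w$ and, for $x\in V'$,
\begin{equation}\label{riemann}
e^{\tau\Delta}F(x)-F(x)=\int_{0}^{\tau}e^{t\Delta}w(x)\,dt-\int_{1}^{1+\tau}e^{t\Delta}w(x)\,dt.
\end{equation}
On a disc in $V'$ choose a smooth $q$ with $\Delta q=e^{\Delta}w$. Suppose that $F+q-\eta$ has a local maximum at $x$, where $\eta$ is harmonic near $x$. Then $\eta-q$ plus a constant touches $F$ from above at $x$. Positivity and off-diagonal decay of the heat kernel give
$$\limsup_{\tau\to0}\tau^{-1}\big(e^{\tau\Delta}F(x)-F(x)\big)\leq\Delta(\eta-q)(x)=-e^{\Delta}w(x).$$
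This contradicts \eqref{liminf} and \eqref{riemann}. Hence $F+q$ is subharmonic, and $w=\Delta(F+q)\geq0$.

So on $V'$ the distribution $u$ lies between the functions $\pm(|f|+J+1)$. It is therefore an integrable function there, and $e^{t\Delta}u\to u$ almost everywhere in $V'$. Thus $u=f$ on $V'$, although $V'$ meets $Z$. This is the required contradiction.
\end{proof}

\section{Flat model limits}\label{sec:flat}

In this section and the next we assume the hypotheses of Proposition \ref{prop:main}. After shrinking $V$ about an exposed point, we may suppose that a single non-empty cone $\Gamma$ is tame on $V$.

Put $\kappa=\gamma-\beta\in(0,1)$. Since $T$ has finite order, there is an integer $L\geq2$ with
\begin{equation}\label{order}
|\langle T_{z,r},\Phi\rangle|\leq Cr^{-L}\norm{\Phi}_{C^{L}(\R^{2})}\qquad(z\in\R^{2},\ 0<r\leq1).
\end{equation}
In particular $|h_{r}*T|\leq Cr^{-L}$. Fix integers $Q$ and $m$ such that
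\begin{equation}\label{const}
\kappa(Q-L)>L,\qquad m>Q,\qquad\frac{L}{m-L}\leq\frac{\kappa}{4}.
\end{equation}
For $W\in\Sch'$ define
$$\norm{W}=\sup_{0<\rho\leq1,\ y\in\R^{2}}\Big(\frac{\rho}{1+|y|}\Big)^{m}|h_{\rho}*W(y)|,$$
so that
\begin{equation}\label{scaling}
\norm{W_{z,r}}=\sup_{0<\rho\leq r,\ x\in\R^{2}}\Big(\frac{\rho}{r+|x-z|}\Big)^{m}|h_{\rho}*W(x)|.
\end{equation}
It follows that
\begin{equation}\label{shift}
\norm{W_{z',r}}\leq(1+|z-z'|/r)^{m}\norm{W_{z,r}},\qquad\norm{W_{z,r/2}}\leq2^{m}\norm{W_{z,r}}.
\end{equation}

From now on $\Delta$ is the Euclidean Laplacian. Taylor's formula at $t=1$ gives
$$\langle W,\Phi\rangle=\sum_{j<m}\frac{1}{j!}\langle h*W,(-\Delta)^{j}\Phi\rangle+\int_{0}^{1}\frac{t^{m-1}}{(m-1)!}\langle h_{\sqrt{t}}*W,(-\Delta)^{m}\Phi\rangle\,dt.$$
So $|\langle W,\Phi\rangle|$ is at most $\norm{W}$ times a fixed Schwartz seminorm of $\Phi$. A sequence $W_{n}$ that is bounded in norm therefore has a subsequence converging in $\Sch'$ to some $W$. Along it $\norm{W}\leq\liminf\norm{W_{n}}$, and $h_{\rho}*W_{n}\to h_{\rho}*W$ with all derivatives, locally uniformly in $y$ and $\rho>0$.

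Write $N(z,r)=\norm{T_{z,r}}$. This is positive, and it is at most $Cr^{-L}$ for $r\leq1$. Take an open set $V'$, relatively compact in $V$, that meets $Z$. If $r^{\gamma}N(x,r)$ is bounded on $V'\times(0,1]$, then Proposition \ref{prop:main} holds. We therefore assume, for a contradiction, that
\begin{equation}\label{contra}
\sup_{x\in V',\ 0<r\leq1}r^{\gamma}N(x,r)=\infty.
\end{equation}

\begin{lemma}\label{lem:pick}
Suppose that $r\leq1$ and $N(x,r)\geq1$. Then the supremum \eqref{scaling} defining $N(x,r)$ is attained at some point $x'$ and scale $r'\leq r$, and
$$N(x',r')=|h_{r'}*T(x')|\geq(r/r')^{m}N(x,r),\qquad(r+|x'-x|)^{m}\leq C(r')^{m-L}.$$
\end{lemma}

\begin{proof}
Attainment and the last inequality follow from $|h_{\rho}*T|\leq C\rho^{-L}$ and $m>L$. For $\rho\leq r'$ and any $x''$, maximality gives
$$\frac{|h_{\rho}*T(x'')|}{|h_{r'}*T(x')|}\leq\Big(\frac{r'}{\rho}\cdot\frac{r+|x''-x|}{r+|x'-x|}\Big)^{m}\leq\Big(\frac{r'+|x''-x'|}{\rho}\Big)^{m}.$$
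This proves the equality. The remaining inequality is immediate from \eqref{scaling}.
\end{proof}

A \emph{blow-up} is a sequence $W_{n}=A_{n}^{-1}T_{z_{n},r_{n}}$ in which $z_{n}$ converges to a point of $V$ and
$$r_{n}\to0,\qquad A_{n}r_{n}^{\gamma}\to\infty,\qquad\sup_{n}\norm{W_{n}}<\infty.$$
A \emph{limit} is the limit in $\Sch'$ of a convergent blow-up. By \eqref{contra} and Lemma \ref{lem:pick} there is a blow-up with $\norm{W_{n}}=|h*W_{n}(0)|=1$. So non-zero limits exist.

\begin{lemma}\label{lem:basic}
Let $W_{n}\to W$ be a blow-up. Fix $0<\rho\leq1$, and put $G_{n}=h_{\rho}*W_{n}$ and $G=h_{\rho}*W$.
\begin{enumerate}
\item[(a)] $\hat{W}=0$ on $\Gamma\cup(-\Gamma)$.
\item[(b)] For each $R$ we have $|G_{n}|\leq Cr_{n}^{\kappa}$ on $\supp W_{n}\cap\{|y|\leq R\}$ when $n$ is large.
\item[(c)] $G^{Q}W=0$. In particular $G=0$ on $\supp W$.
\end{enumerate}
\end{lemma}

\begin{proof}
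Since $\Gamma$ is tame and $r_{n}^{-\beta}/A_{n}=o(r_{n}^{\kappa})$, we have $\hat{W}=0$ on $-\Gamma$. As $W$ is real, (a) follows.

For (b), apply \eqref{onZ} at the point $z_{n}+r_{n}y$ and the scale $\rho r_{n}$. The distributions $(W_{n})_{y,\rho}$ with $|y|\leq R$ are bounded in $\Sch'$, so $|G_{n}(y)|\leq Cr_{n}^{-\beta}/A_{n}+Cr_{n}$.

For (c), let $\varphi\in C_{c}^{\infty}(\{|y|<R\})$ and let $\epsilon_{n}=Cr_{n}^{\kappa}$ be the bound in (b). Take $\chi\in C_{c}^{\infty}(\R)$ equal to $1$ on $[-2,2]$. The functions $\varphi G_{n}^{Q}$ and $\varphi G_{n}^{Q}\chi(G_{n}/\epsilon_{n})$ agree near $\supp W_{n}$. The second has $C^{L}$ norm $O(\epsilon_{n}^{Q-L})$. By \eqref{order} and \eqref{const},
$$|\langle W_{n},\varphi G_{n}^{Q}\rangle|\leq Cr_{n}^{-L+\kappa(Q-L)}\to0.$$
The left side tends to $|\langle W,\varphi G^{Q}\rangle|$.
\end{proof}

Call $y$ a \emph{regular point} of $W$ if, for some $0<\rho\leq1$, the function $G=h_{\rho}*W$ satisfies $(G(y),\nabla G(y))\neq0$. The regular points form an open set.

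\begin{lemma}\label{lem:regular}
Let $W\in\Sch'$ be real and non-zero. Then every non-empty set $\Sigma\subset\R^{2}$ without isolated points contains a regular point of $W$.
\end{lemma}

\begin{proof}
Suppose not, and put $G(t,y)=h_{\sqrt{t}}*W(y)$. All its $y$-derivatives of order at most $l=1$ vanish on $(0,1]\times\Sigma$. Assume this for some $l\geq1$, and let $F$ be a $y$-derivative of $G$ of order $l-1$. Let $y\in\Sigma$, and let $e$ be a limit of directions from $y$ to other points of $\Sigma$ that tend to $y$.

Since $\nabla F=0$ on $\Sigma$, the Hessian of $F$ at $y$ annihilates $e$. Its trace is $\partial_{t}F(t,y)=0$. A real symmetric $2\times2$ matrix with these two properties is zero, so the derivatives of order $l+1$ vanish too. By induction $G(t,\cdot)$ vanishes to infinite order on $\Sigma$. It is real analytic, hence zero, and so $W=0$.
\end{proof}

The next lemma is the precise form of Observation 3.

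\begin{lemma}\label{lem:zoom}
Let $W_{n}\to W$ be a blow-up and let $y_{0}$ be a regular point of $W$. Suppose that $y_{n}\to y_{0}$, $\theta_{n}\to0$ and $r_{n}^{\kappa}=o(\theta_{n})$. Then the limits of all convergent sequences $b_{n}\in\supp(W_{n})_{y_{n},\theta_{n}}$ lie on one line. In particular, if scalar multiples of $(W_{n})_{y_{n},\theta_{n}}$ converge in $\Sch'$, their limit is supported in that line.
\end{lemma}

\begin{proof}
Choose $\rho$ with $(G(y_{0}),\nabla G(y_{0}))\neq0$. Let $b_{n}\to b$ and $b_{n}'\to b'$ be two such sequences. Lemma \ref{lem:basic}(b) gives $G(y_{0})=0$, so $\nabla G(y_{0})\neq0$. It also gives
$$\nabla G(y_{0})\cdot(b-b')=\lim_{n\to\infty}\frac{G_{n}(y_{n}+\theta_{n}b_{n})-G_{n}(y_{n}+\theta_{n}b_{n}')}{\theta_{n}}=0.$$
For the last assertion, note that each point in the support of a limit of distributions is a limit of points of their supports.
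\end{proof}

We call a limit \emph{flat} if it is non-zero and is supported in a line.

\begin{lemma}\label{lem:flat}
Let $W$ be a flat limit, and choose Euclidean coordinates in which its line is $\{y_{1}=0\}$. Then
\begin{equation}\label{layer}
W=\sum_{j=0}^{k}q_{j}(y_{2})\delta^{(j)}(y_{1}),
\end{equation}
where the $q_{j}$ are polynomials, $q_{k}\neq0$ and $k<Q$.
\end{lemma}

\begin{proof}
A tempered distribution supported in this line has the form \eqref{layer} with $q_{j}\in\Sch'(\R)$; see \cite[Theorem 2.3.5]{Hormander}. Thus $\hat{W}=\sum(i\xi_{1})^{j}\hat{q}_{j}(\xi_{2})$. Every horizontal line other than $\{\xi_{2}=0\}$ meets the open set $\Gamma\cup(-\Gamma)$, on which $\hat{W}$ vanishes. Hence each $\hat{q}_{j}$ is supported at the origin, and $q_{j}$ is a polynomial.

Take a segment of the line on which $q_{k}\neq0$. By Lemma \ref{lem:regular} it contains a regular point. The corresponding $G$ vanishes on the line, so near that point it is $y_{1}$ times a non-vanishing smooth function. By Lemma \ref{lem:basic}(c) we have $y_{1}^{Q}W=0$ there, which forces $k<Q$.
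\end{proof}

We call $k$ the \emph{order} of $W$. Taking any point of the line as origin, \eqref{layer} splits $W$ into finitely many homogeneous parts $W^{d}$ of integer degrees $d\geq-k-1>-m$. They satisfy
\begin{equation}\label{homog}
W_{0,\theta}=\sum_{d}\theta^{d}W^{d},\qquad W^{-k-1}=q_{k}(0)\delta^{(k)}(y_{1}).
\end{equation}
The bound $Q$ on the order does not depend on $m$. This lets us upgrade weak convergence to local convergence in norm.

\begin{lemma}\label{lem:strong}
Let $W_{n}\to W$ be a blow-up with $W$ flat, and let $\Sigma$ be a compact set of regular points of $W$. Then
$$\sup_{y\in\Sigma,\ 0<\rho\leq1}\rho^{m}|h_{\rho}*(W_{n}-W)(y)|\to0.$$
\end{lemma}

\begin{proof}
The convergence is uniform for $\rho$ bounded below. Also $|h_{\rho}*W|\leq C\rho^{-Q}$ on $\Sigma$, by Lemma \ref{lem:flat}. So if the assertion fails then, along a subsequence, there are $y_{n}\to y_{0}\in\Sigma$, $\theta_{n}\to0$ and $c>0$ with
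$$\theta_{n}^{m}|h_{\theta_{n}}*W_{n}(y_{n})|\geq c.$$
Put $W_{n}'=\theta_{n}^{m}(W_{n})_{y_{n},\theta_{n}}$. Then $|h*W_{n}'(0)|\geq c$, and
$$|h_{\rho}*W_{n}'(y)|\leq C\rho^{-m}(1+|y_{n}+\theta_{n}y|)^{m}\qquad(0<\rho\leq1/\theta_{n}).$$
Since $m>\gamma$, the sequence $W_{n}'$ is a blow-up. A subsequence converges to some $W'\neq0$, and $|h_{\rho}*W'|\leq C\rho^{-m}$ on $\R^{2}$ for \emph{all} $\rho>0$.

By \eqref{order} we have $c\leq C\theta_{n}^{m}(r_{n}\theta_{n})^{-L}$. With \eqref{const} this gives $\theta_{n}\geq c'r_{n}^{\kappa/4}$. So $W'$ is flat, by Lemma \ref{lem:zoom}. Placing the origin on its line, we find for each $y$ that
$$\sum_{d>-m}\rho^{d}\,h*(W')^{d}(y)=h_{\rho}*W'(\rho y)=O(\rho^{-m})\qquad(\rho\to\infty).$$
Every term must therefore vanish. Hence $W'=0$, a contradiction.
\end{proof}

For a unit vector $e$ write $D_{k,e}(y)=\delta^{(k)}(e\cdot y)$. The function $h*D_{k,e}$ is a Gaussian in $e\cdot y$ times a Hermite polynomial of degree $k$. The zeros of that polynomial are simple, so \emph{every point is regular for $D_{k,e}$}. The origin is one of the zeros exactly when $k$ is odd.

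\begin{prop}\label{prop:layer}
Flat limits exist, and the largest order $k$ of a flat limit is odd. There is a blow-up $A_{n}^{-1}T_{z_{n},R_{n}}$, with every $z_{n}$ exposed, that converges to a non-zero multiple of some $D_{k,e}$.
\end{prop}

\begin{proof}
Let $W_{n}\to W\neq0$ be a blow-up. If the Fourier transform of a tempered distribution vanishes on an open cone, then its wave front set contains no direction in that cone \cite[Lemma 8.1.7]{Hormander}. At an isolated point of the support, the wave front set contains every direction. So by Lemma \ref{lem:basic}(a) the support of $W$ has no isolated points, and by Lemma \ref{lem:regular} it contains a regular point $y_{0}$.

By Lemma \ref{lem:basic}(c), near $y_{0}$ the support lies in a smooth curve. Thus $W$ is not a bounded function in any neighbourhood of $y_{0}$, and $h_{\theta}*W(y)$ is unbounded as $(y,\theta)\to(y_{0},0)$. Passing to a sufficiently sparse subsequence of the blow-up, we find $y_{n}\to y_{0}$ and $\theta_{n}\to0$ with
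$$|h_{\theta_{n}}*W_{n}(y_{n})|\to\infty,\qquad\theta_{n}\geq r_{n}^{\kappa/4},\qquad A_{n}(r_{n}\theta_{n})^{\gamma}\to\infty.$$
Apply Lemma \ref{lem:pick} at the point $z_{n}+r_{n}y_{n}$ and the scale $r_{n}\theta_{n}$. Write the resulting point and scale as $z_{n}+r_{n}y_{n}'$ and $r_{n}\theta_{n}'$. By maximality and the bound on $\norm{W_{n}}$,
$$|h_{\theta_{n}}*W_{n}(y_{n})|\leq\Big(\frac{\theta_{n}'}{\theta_{n}+|y_{n}'-y_{n}|}\Big)^{m}|h_{\theta_{n}'}*W_{n}(y_{n}')|\leq C\Big(\frac{1+|y_{n}'|}{\theta_{n}+|y_{n}'-y_{n}|}\Big)^{m}.$$
Hence $y_{n}'\to y_{0}$. Lemma \ref{lem:pick} also gives
$$r_{n}\theta_{n}'\geq c(r_{n}\theta_{n})^{m/(m-L)}\geq cr_{n}^{(1+\kappa/4)^{2}},$$
so $r_{n}^{\kappa}=o(\theta_{n}')$. By the same lemma, the distributions $(W_{n})_{y_{n}',\theta_{n}'}$ divided by their norms form a blow-up whose subsequential limits are non-zero. These limits are flat by Lemma \ref{lem:zoom}.

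Since orders are less than $Q$, we may now let $W_{n}\to W$ be a blow-up with $W$ flat of the largest order $k$. By Lemma \ref{lem:regular} there is a regular point on its line at which $q_{k}\neq0$. By \eqref{shift} we may translate the blow-up so that this point is the origin. Choose a closed disc $\Sigma$ of regular points centred at the origin.

Fix $0<\theta\leq1$ and consider \eqref{scaling} for $(W_{n}-W)_{0,\theta}$. The contribution of $\Sigma$ tends to zero, by Lemma \ref{lem:strong}. The contribution of its complement is bounded independently of $n$ and $\theta$. Each $W^{d}$ has finite norm, since it is a linear combination of finitely many of the dilates $W_{0,2^{-i}}$. So \eqref{homog} gives
$$\limsup_{n\to\infty}\norm{\theta^{k+1}(W_{n})_{0,\theta}-q_{k}(0)D_{k,e}}\leq C\theta,$$
where $e$ is normal to the line. Letting $\theta=\theta_{n}\to0$ slowly enough, we obtain a blow-up $A_{n}^{-1}T_{z_{n},R_{n}}$ that converges to $q_{k}(0)D_{k,e}$. By Lemma \ref{lem:basic}(c) we have $h*D_{k,e}(0)=0$, so $k$ is odd.

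The origin is in the support of this limit, so the distance from $z_{n}$ to $Z$ is $o(R_{n})$. Exposed points are dense, so we may move $z_{n}$ by $o(R_{n})$ to an exposed point. This changes neither the limit nor, by \eqref{shift}, the boundedness of the norms.
\end{proof}

\section{From flat limits to a single point}\label{sec:point}

Proposition \ref{prop:layer} does not yet contradict anything, because the constants in the definition of an exposed point may deteriorate along the sequence $z_{n}$. We need to see the layer at one fixed exposed point. Put
$$a(z,r)=|\nabla(h*T_{z,r})(0)|,\qquad K_{0}=\frac{\norm{D_{k,e}}}{|\nabla(h*D_{k,e})(0)|}.$$
Since $k$ is odd and $k+1<m$, the constant $K_{0}$ is finite. It does not depend on $e$. For the blow-up of Proposition \ref{prop:layer}, the ratio $a(z_{n},R_{n})/A_{n}$ has a positive limit. So there is $C_{0}$ such that
\begin{equation}\label{start}
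N(z_{n},R_{n})\leq C_{0}a(z_{n},R_{n})\ \text{ for large }n,\qquad R_{n}^{\gamma}a(z_{n},R_{n})\to\infty.
\end{equation}
Fix constants
$$K>\max(K_{0},2^{m}C_{0}),\qquad\max(k,\gamma)<\sigma<k+1.$$
Such a $\sigma$ exists because $k\geq1$ and $\gamma<2$. We say that a scale $r$ is \emph{good} at $z$ if
\begin{equation}\label{good}
N(z,r)\leq Ka(z,r)\quad\text{and}\quad a(z,r)\geq2^{\sigma}a(z,2r).
\end{equation}
A long run of good scales forces $T$ to look like the layer again. This is where we use that $k$ is maximal.

\begin{lemma}\label{lem:run}
Let $x_{n}\in Z$ converge to a point of $V$. Let $\rho_{n}\to0$, with $\rho_{n}^{\gamma}a(x_{n},\rho_{n})\to\infty$. Suppose that $i_{n}\to\infty$ and that the scales $\rho_{n},\rho_{n}/2,\dots,r_{n}=2^{-i_{n}}\rho_{n}$ are all good at $x_{n}$. Then $T_{x_{n},r_{n}}/a(x_{n},r_{n})$ is a blow-up, and a subsequence converges to a non-zero multiple of some $D_{k,e}$.
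\end{lemma}

\begin{proof}
Since $\sigma>\gamma$, the quantity $r^{\gamma}a(x_{n},r)$ increases as $r$ runs down through these scales. So if $r_{n}'$ is any one of them, $T_{x_{n},r_{n}'}/a(x_{n},r_{n}')$ is a blow-up. Each of its subsequential limits $W$ has $|\nabla(h*W)(0)|=1$, so it is non-zero and has the origin as a regular point.

We use this twice: for $r_{n}$ itself, and for $r_{n}'=2^{j_{n}}r_{n}$, where $j_{n}\leq i_{n}$ tends to infinity so slowly that $(r_{n}')^{\kappa}=o(2^{-j_{n}})$. Pass to a subsequence along which both blow-ups converge, and let $W$ be the limit of the first. Apply Lemma \ref{lem:zoom} to the second, with $y_{n}=0$ and $\theta_{n}=2^{-j_{n}}$. It shows that $W$ is supported in a line. Since $x_{n}\in Z$, this line contains the origin.

Thus $W$ is flat, and its order is at most $k$. By \eqref{good}, for each fixed $j\geq0$,
$$\norm{W_{0,2^{j}}}\leq\liminf_{n\to\infty}\frac{N(x_{n},2^{j}r_{n})}{a(x_{n},r_{n})}\leq K2^{-j\sigma}.$$
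Letting $j\to\infty$ in \eqref{homog}, we see that $W^{d}=0$ for all $d>-\sigma$. As $\sigma>k$, only $d=-k-1$ remains. So $W$ is a multiple of $D_{k,e}$.
\end{proof}

\begin{prop}\label{prop:persist}
Let $z_{n}$ and $R_{n}$ be as in Proposition \ref{prop:layer}. If $n$ is large enough, then every scale $2^{-i}R_{n}$, $i\geq0$, is good at $z_{n}$.
\end{prop}

\begin{proof}
Otherwise, along a subsequence, there is a first scale $r_{n}=2^{-i_{n}}R_{n}$ that is not good. We claim that, along a further subsequence, positive multiples of $T_{z_{n},r_{n}}$ form a blow-up converging to a non-zero multiple of some $D_{k,e}$. If $i_{n}$ is constant, this follows from Proposition \ref{prop:layer}. If $i_{n}\to\infty$, it follows from Lemma \ref{lem:run}, applied to the scales $R_{n},\dots,2r_{n}$. In both cases we use \eqref{shift} and the homogeneity of $D_{k,e}$ to pass to the scale $r_{n}$.

By that homogeneity,
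$$\frac{a(z_{n},r_{n})}{a(z_{n},2r_{n})}\to2^{k+1}>2^{\sigma}.$$
So the second inequality in \eqref{good} holds at $r_{n}$ for large $n$. Consequently
\begin{equation}\label{growth}
a(z_{n},2^{j}r_{n})\leq2^{-j\sigma}a(z_{n},r_{n})\qquad(0\leq j\leq i_{n}).
\end{equation}

To check the first inequality, split the supremum \eqref{scaling} defining $N(z_{n},r_{n})$ into two parts. Every point is regular for $D_{k,e}$, so by Lemma \ref{lem:strong} the part with $|x-z_{n}|\leq2^{m}r_{n}$ is at most $(K_{0}+o(1))a(z_{n},r_{n})$.

For the other part put $j=\min(i_{n},m)$. There $2^{j}r_{n}+|x-z_{n}|\leq2|x-z_{n}|$, so this part is at most $2^{m}N(z_{n},2^{j}r_{n})$. We bound this in two cases.
\begin{itemize}
\item If $i_{n}\leq m$, then $2^{j}r_{n}=R_{n}$. By \eqref{start} and \eqref{growth} the bound is at most $2^{m}C_{0}a(z_{n},r_{n})$.
\item If $i_{n}>m$, then $2^{m}r_{n}$ is good. By \eqref{growth} the bound is at most $2^{m-m\sigma}Ka(z_{n},r_{n})$.
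\end{itemize}
All these quantities are at most $Ka(z_{n},r_{n})$ for large $n$. So $r_{n}$ is good, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Assume \eqref{contra}. By Proposition \ref{prop:persist} there are an exposed point $z\in V$ and $R>0$ such that all the scales $2^{-i}R$ are good at $z$. Since $\sigma>\gamma$, we have $(2^{-i}R)^{\gamma}a(z,2^{-i}R)\to\infty$. Apply Lemma \ref{lem:run} with $x_{n}=z$, $\rho_{n}=2^{-n}R$ and $i_{n}=n$. It gives a blow-up centred at the fixed point $z$ that converges to $W=cD_{k,e}$, with $c\neq0$.

Let $\nu$ be the vector attached to $z$ in the definition of an exposed point. Its first property puts the line $\supp W$ inside the half-plane $\{\nu\cdot y\leq0\}$. Hence $e=\pm\nu$. Its second property shows, as in Lemma \ref{lem:basic}(a), that $\hat{W}$ vanishes near $\pm\nu$. But the Fourier transform of $D_{k,\nu}$ has the whole line $\R\nu$ as its support. So \eqref{contra} is false, and the proposition follows.
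\end{proof}

\section{Testing the hypotheses}\label{sec:ex}

We finish with three elementary examples on $S^{2}\subset\R^{3}$. No novelty is claimed for them.

\subsection{Growth of convergent series}

\begin{example}\label{ex:beams}
Let $p_{j}$ be the unit vector in the direction of $(1,j^{-1},j^{-2})$, and complete it to an orthonormal basis $p_{j},v_{j},w_{j}$. For $\ell=2^{j}$, $j\geq1$, take the highest weight harmonic
$$Y_{\ell}(x)=\ell^{B}(v_{j}\cdot x+iw_{j}\cdot x)^{\ell},$$
and let all other terms be zero. Then $\norm{Y_{\ell}}_{L^{2}}\approx\ell^{B-1/4}$ for these $\ell$. For each $x\in S^{2}$ there is $c_{x}>0$ such that $|p_{j}\cdot x|\geq c_{x}j^{-2}$ for large $j$. Therefore
$$|Y_{\ell}(x)|=\ell^{B}\big(1-(p_{j}\cdot x)^{2}\big)^{\ell/2}\leq2^{jB}\exp(-c_{x}^{2}2^{j-1}j^{-4}),$$
and the series converges absolutely at every point.
\end{example}

For large $B$ the Riemann function of this series is not integrable. So Rudin's hypothesis cannot be deduced from convergence and polynomial growth alone. The same computation works with $2^{j^{2}}$ in place of $\ell^{B}$. Thus \eqref{poly} does not follow from convergence either, and it is a real restriction in Theorem \ref{thm:conv}.

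\subsection{Layers on the equator}

Here $P_{\ell}$ denotes the Legendre polynomial of degree $\ell$.

\begin{example}
Let $u$ be arc length measure on the equator, and let $E$ consist of the equator and the two poles. The terms $Y_{\ell}(x)=c(2\ell+1)P_{\ell}(0)P_{\ell}(x_{3})$ are bounded at each point outside $E$, and $e^{t\Delta}u\to0$ there. So in Theorem \ref{thm:heat} with $\alpha=0$ the bound on the dimension of $E$ cannot be relaxed to allow dimension $1$.
\end{example}

\begin{example}
Let $u$ be the double layer on the equator. Then $e^{t\Delta}u(x)\to0$ at every point, while $Y_{\ell}(x)=c(2\ell+1)P_{\ell}'(0)P_{\ell}(x_{3})$ is $O(\ell)$ away from the poles. So the second condition in \eqref{hyp} cannot be dropped. In suitable local coordinates this distribution satisfies \eqref{onZ} and has tame cones. It escapes Proposition \ref{prop:main} only because no tame cone contains the normal to its support.
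\end{example}

\begin{thebibliography}{99}

\bibitem{AQ} M.~L. Agranovsky and E.~T. Quinto, Injectivity sets for the Radon transform over circles and complete systems of radial functions, \emph{J. Funct. Anal.} 139 (1996), 383--414.

\bibitem{AshWang} J.~M. Ash and G.~Wang, Some spherical uniqueness theorems for multiple trigonometric series, \emph{Ann. of Math.} 151 (2000), 1--33.

\bibitem{BGV} N.~Berline, E.~Getzler and M.~Vergne, \emph{Heat Kernels and Dirac Operators}, Springer, 1992.

\bibitem{Bourgain} J.~Bourgain, Spherical summation and uniqueness of multiple trigonometric series, \emph{Internat. Math. Res. Notices} (1996), no.~3, 93--107.

\bibitem{Connes} B.~Connes, Sur les coefficients des s\'eries trigonom\'etriques convergentes sph\'eriquement, \emph{C. R. Acad. Sci. Paris S\'er. A} 283 (1976), 159--161.

\bibitem{Cooke} R.~Cooke, A Cantor--Lebesgue theorem in two dimensions, \emph{Proc. Amer. Math. Soc.} 30 (1971), 547--550.

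\bibitem{Hormander} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{Meaney} C.~Meaney, Uniqueness of spherical harmonic expansions, \emph{J. Analyse Math.} 41 (1982), 109--129.

\bibitem{Peetre} J.~Peetre, On spaces of Triebel--Lizorkin type, \emph{Ark. Mat.} 13 (1975), 123--130.

\bibitem{PinskyTaylor} M.~Pinsky and M.~Taylor, Pointwise Fourier inversion: a wave equation approach, \emph{J. Fourier Anal. Appl.} 3 (1997), 647--703.

\bibitem{Rudin50} W.~Rudin, Uniqueness theory for Laplace series, \emph{Trans. Amer. Math. Soc.} 68 (1950), 287--303.

\bibitem{Rudin55} W.~Rudin, Laplace series and sets of logarithmic capacity zero, \emph{Proc. Amer. Math. Soc.} 6 (1955), 915--918.

\bibitem{Shapiro57} V.~L. Shapiro, Uniqueness of multiple trigonometric series, \emph{Ann. of Math.} 66 (1957), 467--480.

\bibitem{ShapiroBook} V.~L. Shapiro, \emph{Fourier Series in Several Variables with Applications to Partial Differential Equations}, CRC Press, 2011.

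\bibitem{Simon} L.~Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997), 391--407.

\bibitem{Sogge} C.~D. Sogge, \emph{Hangzhou Lectures on Eigenfunctions of the Laplacian}, Princeton University Press, 2014.

\end{thebibliography}

\end{document}
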